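\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\dd}{\,\mathsf{d}}
\newcommand{\dft}{\mathsf{def}}

\title{Antiderivatives For The Cauchy-Riemann Operator\\ On A Reflexive Banach Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks
\maketitle

\begin{abstract}
An antiderivative of a $(0,1)$-form $f$ on a complex Banach space is a solution of $\dbar u=f$. Lempert proved that closed Lipschitz forms on balls of $\ell^1$ have antiderivatives, and asked why this space should be special. His local result has been extended to $\mathcal{L}_1$-spaces, which in infinite dimensions are never reflexive. In this paper, we show that every closed, locally Lipschitz $(0,1)$-form on a pseudoconvex open subset of Tsirelson's reflexive space has an antiderivative. The proof integrates over the scalars to reduce the problem to one without derivatives: a function which is almost linear in each variable should be almost multilinear. We also show that for smooth forms with values in arbitrary Banach spaces, local antiderivatives can fail to exist on every infinite-dimensional space with an unconditional basis other than $\ell^1$.
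\end{abstract}

\section{Introduction}

A function of one real variable can be recovered from its derivative, up to a constant of integration:
\[ u(x)=u(0)+\int_0^x u'(t)\dd t \]
The same formula, used on each ray through the origin, gives an antiderivative of a closed $1$-form $f$ on a ball of any dimension:
\[ u(x)=\int_0^1 f(tx;x)\dd t \]
For the Cauchy-Riemann operator $\dbar$, the counterpart in one variable is the Cauchy-Pompeiu formula, where $\mathsf{d}A$ is area measure and $|z|<1$:
\[ u(z)=\frac{1}{2\pi\mathrm{i}}\int_{|\zeta|=1}\frac{u(\zeta)}{\zeta-z}\dd\zeta-\frac1\pi\int_{|\zeta|<1}\frac{\partial u}{\partial\overline\zeta}(\zeta)\,\frac{\mathsf{d}A(\zeta)}{\zeta-z} \]
The constant of integration has now become an arbitrary holomorphic function. In several variables, these functions must be chosen coherently over all complex lines. In finite dimensions this is always possible on a ball, by the Dolbeault-Grothendieck Lemma. In infinite dimensions the answer depends on the space.

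Coeur\'e found a closed $C^1$ form on Hilbert space which has no antiderivative on any open set (see \cite{mazet}). Lempert gave such forms of class $C^{p-1}$ on $\ell^p$ \cite[Theorem 9.1]{lempert2}, and Patyi gave one of class $C^\infty$ on a specially constructed Banach space \cite{patyi}. Positive results for general classes of spaces either ask more of the form, such as a global growth condition \cite{lempert1}, or ask less of the solution, which is then defined on a thin subset \cite{raboin} or almost everywhere for a Gaussian measure \cite{yuzhang}.

The exception is $\ell^1$. Lempert proved that a closed Lipschitz $(0,1)$-form on a ball of $\ell^1$ has an antiderivative, and noted that the same is true for forms with values in a Fr\'echet space \cite[Theorem 1.1]{lempert2}. In his introduction he writes: ``\ldots the question arises: why $l^1$ of all Banach spaces? We cannot fully answer this question; and indeed similar theorems are likely to hold for whole classes of Banach spaces''. Defant and Zerhusen later extended local solvability to $\mathcal{L}_1$-spaces \cite{dz}, which are assembled from almost the same finite-dimensional pieces as $\ell^1$. To our knowledge, no other infinite-dimensional Banach space is known in the literature on which every closed smooth $(0,1)$-form has local antiderivatives. In particular, no reflexive one is known. The main objective of this paper is to show that Tsirelson's space \cite{tsirelson,fj} is such a space.

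Our approach has a parallel in Lemay's work on antiderivatives in differential linear categories \cite{lemay}. There, the monoidal unit acts on every object by scaling. As a result, one obtains antiderivatives on all objects, including all convenient vector spaces, by checking the Second Fundamental Theorem of Calculus on the unit alone. That theorem does not apply to $\dbar$, but one step of our argument resembles it. We prove one fundamental theorem on the unit $\C$, and transport it to a Banach space using $n$ independent scalar actions. This turns the degree $n$ part of the constant of integration into a function of $n$ vectors which is almost linear in each of them. All derivatives have then disappeared, and so we can argue by induction on $n$ without losing any regularity.

\subparagraph*{Main Results:} We say that a Banach space is of \emph{Tsirelson type} if it has a normalized $1$-unconditional basis $(e_j)$ such that any $m$ disjointly supported vectors beyond $e_m$ satisfy a uniform lower $\ell^1$ estimate (Definition \ref{typedef}). Our main technical result is:

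\begin{customthm}{\ref{stabthm}} Let $X$ be of Tsirelson type. There are constants $m_0$ and $C_1$ with the following property. Let $m\geq m_0$ and $1\leq n\leq m\leq N$, and let $U$ be a bounded symmetric function of $n$ vectors from the closed unit ball of $\mathrm{span}\{e_m,\ldots,e_N\}$. If $U$ is within $\varepsilon$ of a linear functional in each variable separately, then $U$ is within $C_1^n\varepsilon$ of an $n$-linear form.
\end{customthm}

From it we obtain the antiderivatives that we are after:

\begin{customthm}{\ref{mainthm}} Let $X$ be of Tsirelson type, for example Tsirelson's reflexive space, and let $\Omega\subseteq X$ be pseudoconvex and open. For every closed, locally Lipschitz $(0,1)$-form $f$ on $\Omega$ there is a $u\in C^1(\Omega)$ with $\dbar u=f$. If $f$ is of class $C^k$, where $1\leq k\leq\infty$, then so is $u$.
\end{customthm}

So for scalar forms, Lempert's theorem holds beyond the $\mathcal{L}_1$-spaces. For vector-valued forms, his question has the opposite answer:

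\begin{customthm}{\ref{vecthm}} Let $X$ be an infinite-dimensional complex Banach space with an unconditional basis, not isomorphic to $\ell^1$. Then there are a Banach space $Y$ and a closed $Y$-valued $(0,1)$-form of class $C^\infty$ on $X$ which has no antiderivative on any neighbourhood of $0$.
\end{customthm}

We do not treat $(0,q)$-forms with $q\geq2$, and we do not characterize the spaces on which scalar forms have antiderivatives.

\subparagraph*{Outline:} Section \ref{formsec} recalls forms on Banach spaces and the results of Lempert that we use. Section \ref{unitsec} contains the fundamental theorem on the unit. Section \ref{typesec} reviews spaces of Tsirelson type, and Section \ref{stabsec} proves Theorem \ref{stabthm}. Section \ref{mainsec} combines these to construct antiderivatives, and Section \ref{vecsec} treats vector-valued forms.

\subparagraph*{Conventions:} Banach spaces are complex and $\N=\{0,1,\ldots\}$. A basis $(e_j)_{j\geq1}$ is always normalized and $1$-unconditional, which for an unconditional basis can be arranged by rescaling and renorming. Thus $\|x\|_\infty\leq\|x\|\leq\|x\|_1$. We write $P_I$ for the coordinate projection onto a set of indices $I$, and $X_N$ for the span of $e_1,\ldots,e_N$. The open balls of radius $r$ about $0$ in $X$ and $X_N$ are $B(r)$ and $B_N(r)$. Integrals over a torus $\T^d$ use Haar probability measure, and $t\cdot z$ is the coordinatewise product. In a tuple of vectors $(x^1,\ldots,x^n)$, superscripts label the vectors and subscripts label their coordinates.

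\section{Forms and Antiderivatives on Banach Spaces}\label{formsec}

In this section, we fix our terminology, which follows \cite[Section 2]{lempert2}, and state the three analytic results that we take from the literature.

\begin{definition} Let $\Omega$ be an open subset of a Banach space $X$.
\begin{enumerate}[{\em (i)}]
\item A \textbf{$(0,1)$-form} is a continuous function $f:\Omega\times X\to\C$ which is conjugate linear in its second argument. We set:
\[ |f|_0=\sup_{z,\ \|\xi\|\leq1}|f(z;\xi)| \qquad\qquad |f|_1=\sup_{z\neq w,\ \|\xi\|\leq1}\frac{|f(z;\xi)-f(w;\xi)|}{\|z-w\|} \]
The form is \textbf{Lipschitz} if both are finite.
\item The form $f$ is \textbf{closed} if $\dbar f=0$, in the sense of distributions, on every finite-dimensional subspace.
\item An \textbf{antiderivative} of $f$ is a continuous function $u$ such that $\dbar u=f$, in the sense of distributions, on every finite-dimensional subspace.
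\end{enumerate}
\end{definition}

Forms of class $C^1$ are locally Lipschitz, and two antiderivatives of the same form differ by a holomorphic function. For a $C^1$ function $u$, we write $\partial u(z;\xi)$ for the complex linear part of its derivative.

\begin{proposition}\label{regprop} \cite[Propositions 2.2 and 2.3]{lempert2} \begin{enumerate}[{\em (i)}]
\item If $u_N$ is an antiderivative of $f_N$, and $u_N\to u$ and $f_N\to f$ uniformly on compact subsets of $\Omega$ and $\Omega\times X$ respectively, then $u$ is an antiderivative of $f$.
\item An antiderivative of a Lipschitz form is of class $C^1$, and an antiderivative of a $C^k$ form is of class $C^k$. In both cases $\dbar u=f$ holds pointwise.
\end{enumerate}
\end{proposition}

In finite dimensions, antiderivatives exist with a bound that is exponential in the dimension.

\begin{proposition}\label{finprop} \cite[Corollary 3.2]{lempert2} Let $W$ be a $d$-dimensional space with a normalized $1$-unconditional basis, and let $f$ be a bounded closed $(0,1)$-form on its open unit ball. Then $f$ has an antiderivative $v$ with:
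\[ |v(z)|\leq(2+4d)(1-\|z\|)^{-d}|f|_0 \]
In particular, $|v(z)|\leq12^d|f|_0$ when $\|z\|\leq1/2$.
\end{proposition}

This is the cited estimate with radius $1$, with Euclidean diameter at most $2\sqrt d$, and with the comparison constant $\alpha=\sqrt d$ between the Euclidean and dual norms. It applies to every subspace spanned by $d$ disjointly supported vectors.

The last result lets us pass from local to global antiderivatives. An open set is pseudoconvex if all of its finite-dimensional sections are.

\begin{theorem}\label{vanthm} \cite{lempert3} If $\Omega$ is a pseudoconvex open subset of a Banach space with an unconditional basis, then $H^1(\Omega,\mathcal{O})=0$, where $\mathcal{O}$ is the sheaf of holomorphic functions.
\end{theorem}

\section{Integrating over the Monoidal Unit}\label{unitsec}

In the category of convenient vector spaces \cite{bet}, the action of the unit sends a pair of Dirac functionals $\delta(t)\otimes\delta(x)$ to $\delta(tx)$. So a compactly supported distribution on the scalars defines an operator on smooth functions on every space, and an identity between such distributions gives an identity between operators. In \cite{lemay}, the relevant distribution is integration over $[0,1]$. Ours are the Fourier coefficients on the unit circle. The identity that we need compares the first of them with the derivative at the origin.

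\begin{lemma}\label{unitlem} Let $\varphi$ be of class $C^1$ near the closed unit disc of $\C$, and suppose that $\partial\varphi/\partial\overline\zeta$ has Lipschitz constant $L$ on the disc. Then:
\[ \left|\int_\T\varphi(\theta)\theta^{-1}\dd\theta-\frac{\partial\varphi}{\partial\zeta}(0)\right|\leq2L \]
\end{lemma}
\begin{proof} For $0<s\leq1$, let $a(s)=\int_\T\varphi(s\theta)\theta^{-1}\dd\theta$ and $\mu(s)=a(s)/s$. Then $\mu(s)$ tends to $\partial\varphi/\partial\zeta(0)$ as $s\to0$. In polar coordinates $\zeta=s\theta$ with $\theta=e^{\mathrm{i}\vartheta}$, we have $\partial/\partial\overline\zeta=\frac\theta2(\partial_s+\frac{\mathrm{i}}{s}\partial_\vartheta)$. Integrating by parts in $\vartheta$ gives:
\[ \int_\T\frac{\partial\varphi}{\partial\overline\zeta}(s\theta)\theta^{-2}\dd\theta=\frac12\left(a'(s)-\frac{a(s)}{s}\right)=\frac s2\mu'(s) \]
The left side is unchanged if we subtract a constant from $\partial\varphi/\partial\overline\zeta$, so its modulus is at most $Ls$. Thus $|\mu'|\leq2L$, and the Second Fundamental Theorem of Calculus on $[0,1]$ finishes the proof.
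\end{proof}

\begin{corollary}\label{unitcor} Let $u$ be of class $C^1$ on a ball $B(R)$, with $|\dbar u|_1\leq1$. If $\|c\|+\|w\|<R$, then:
\[ \left|\int_\T u(c+\theta w)\theta^{-1}\dd\theta-\partial u(c;w)\right|\leq2\|w\|^2 \]
\end{corollary}
\begin{proof} Apply Lemma \ref{unitlem} to $\varphi(\zeta)=u(c+\zeta w)$, for which we may take $L=\|w\|^2$.
\end{proof}

The point is that $\partial u(c;w)$ is linear in $w$. So the circle average is close to a linear functional, with an error that does not depend on the dimension.

\section{Banach Spaces of Tsirelson Type}\label{typesec}

We now describe the spaces that we work with, and the one property of them that drives the proof (Lemma \ref{suplem}).

\begin{definition}\label{typedef} A Banach space $X$ with a normalized $1$-unconditional basis is of \textbf{Tsirelson type} if there is a $\kappa\geq1$ such that, for all $m\geq1$ and all vectors $x^1,\ldots,x^m$ with disjoint finite supports contained in $(m,\infty)$:
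\[ \sum_{l=1}^m\|x^l\|\leq\kappa\Big\|\sum_{l=1}^mx^l\Big\| \]
\end{definition}

These are the strongly asymptotic $\ell^1$ bases of \cite{dfko} for which the rate is linear. The space $\ell^1$ is an example. The example of interest is Tsirelson's space $T$, in the form given by Figiel and Johnson \cite{fj}. It is the completion of the finitely supported sequences for the norm satisfying
\[ \|x\|=\max\Big\{\|x\|_\infty,\ \frac12\sup\sum_{l=1}^m\|P_{I_l}x\|\Big\} \]
where the supremum is over all $m$ and all successive finite sets $m<I_1<\cdots<I_m$. The norm of a complex sequence is that of its modulus.

\begin{proposition}\label{Tprop} \cite{fj,co,cs} The space $T$ is reflexive and is of Tsirelson type.
\end{proposition}

The second assertion is the theorem of Casazza and Odell that allowing disjoint sets in place of successive ones, as in Johnson's modification \cite{johnson}, gives an equivalent norm. Note that $T$ is not an $\mathcal{L}_1$-space, since an infinite-dimensional $\mathcal{L}_1$-space contains $\ell^1$.

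Until the end of Section \ref{mainsec}, we fix a space $X$ of Tsirelson type and set:
\[ \Lambda=5\kappa^2 \qquad\qquad g(m)=2^{2^{2^m}} \]
The following self-improvement is standard for Tsirelson's space \cite{cs}.

\begin{lemma}\label{manylem} If $x^1,\ldots,x^K$ have disjoint finite supports contained in $[m,\infty)$ and $K\leq g(m)$, then $\sum_l\|x^l\|\leq\Lambda\|\sum_lx^l\|$.
\end{lemma}
\begin{proof} For $1\leq t\leq m$, the interval $J_t=(m2^{t-1},m2^t]$ consists of $m2^{t-1}$ indices, all larger than $m2^{t-1}$. So two uses of Definition \ref{typedef} give, for every $x$:
\[ \|P_{(m,m2^m]}x\|_1\leq\kappa\sum_{t=1}^m\|P_{J_t}x\|\leq\kappa^2\|x\| \]
Let $m'$ be obtained from $m$ by applying the map $k\mapsto k2^k$ three times, so that $m'\geq g(m)$. For $x=\sum_lx^l$, we then have:
\[ \sum_l\|x^l\|\leq\|P_{[m,m']}x\|_1+\sum_l\|P_{(m',\infty)}x^l\|\leq(1+3\kappa^2+\kappa)\|x\|\leq\Lambda\|x\| \qedhere \]
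\end{proof}

As a consequence, an operator from a tail of $X$ into a space of small dimension can be estimated one basis vector at a time, as if the tail were $\ell^1$.

\begin{lemma}\label{suplem} Let $Z$ be a complex vector space of dimension $d$ with a seminorm $\nu$, and suppose that $5^{2d}\leq g(p)$. Let $b_p,\ldots,b_N\in Z$ satisfy $\nu(\sum_jy_jb_j)\leq\varepsilon\|y\|$ for all $y$ supported in $[p,N]$. Then for all such $y$:
\[ \sum_j|y_j|\,\nu(b_j)\leq2\Lambda\varepsilon\|y\| \]
\end{lemma}
\begin{proof} The unit ball of the dual of $Z/\ker\nu$ has a $\frac12$-net with $K\leq5^{2d}$ elements. This gives linear functionals $\psi_1,\ldots,\psi_K$ with $\max_k|\psi_k|\leq\nu\leq2\max_k|\psi_k|$. Partition $[p,N]$ into sets $I_1,\ldots,I_K$ such that $\nu(b_j)\leq2|\psi_k(b_j)|$ for $j\in I_k$. For suitable $\theta_j\in\T$:
\begin{align*}
\sum_j|y_j|\,\nu(b_j)&\leq~2\sum_k\psi_k\Big(\sum_{j\in I_k}\theta_jy_jb_j\Big)\\
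&\leq~2\varepsilon\sum_k\|P_{I_k}y\| \tag{Unconditionality}\\
&\leq~2\Lambda\varepsilon\|y\| \tag{Lem \ref{manylem}}
\end{align*}
which is the desired bound.
\end{proof}

\section{Almost Multilinear Functions}\label{stabsec}

In this section, we prove Theorem \ref{stabthm}. Almost linear maps are familiar from the theory of twisted sums \cite{kalton}, but we will not need any results from it.

The argument has three steps. We first restrict to a finite grid, so that Lemma \ref{suplem} can be applied to spaces of functions. We then approximate on tuples whose supports come in increasing order, by induction on the number of variables (Proposition \ref{ordprop}). Finally, we cut an arbitrary tuple into short pieces, most choices of which are in increasing order up to a permutation. This last step is in the spirit of the Christ-Kiselev decomposition \cite{ck}.

Fix an integer $m_0\geq12$ such that:
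\begin{equation}\label{m0} 2m(m^2\Lambda^{m+1}+1)+1\leq g(m)\qquad\text{for all }m\geq m_0 \end{equation}
Let $m_0\leq m\leq N$. For $m\leq p\leq N$, let $V_p=\mathrm{span}\{e_m,\ldots,e_p\}$. Write $V=V_N$, and let $B_V$ be its closed unit ball.

\begin{definition} Let $S\subseteq B_V$. The \textbf{defect} of a bounded function $F:S^n\to\C$ is the least number $\dft(F)$ with the following property: whenever all variables but one are fixed, the resulting function is uniformly within $\dft(F)$ on $S$ of a linear functional on $V$.
\end{definition}

The defect is a seminorm. It is bounded by the supremum norm, vanishes on $n$-linear forms, and does not increase when $S$ is made smaller. It controls the error in expanding a function as if it were multilinear.

\begin{lemma}\label{explem} Let $F:B_V^n\to\C$ have defect at most $\varepsilon$, and let $L\geq1$. Suppose that $x^l=\sum_sc^l_sx^{l,s}$ are finite sums with $x^l,x^{l,s}\in B_V$ and $\sum_s|c^l_s|\leq L$. Then:
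\[ \Big|F(x^1,\ldots,x^n)-\sum_{s_1,\ldots,s_n}c^1_{s_1}\cdots c^n_{s_n}F(x^{1,s_1},\ldots,x^{n,s_n})\Big|\leq2nL^n\varepsilon \]
\end{lemma}
\begin{proof} Expand the variables one after another. The $l$-th expansion makes an error of at most $(1+L)\varepsilon$ in each term, and the coefficients of these terms have total modulus at most $L^{l-1}$.
\end{proof}

Our grid is the finite set
\[ D=\{x\in B_V : x_j\in2^{-j}(\mathbb{Z}+\mathrm{i}\mathbb{Z})\text{ for all }j\} \]
and we write $D_p=D\cap V_p$. The grid contains $e_m,\ldots,e_N$ and is preserved by coordinate projections.

\begin{lemma}\label{gridlem} \begin{enumerate}[{\em (i)}]
\item Every $x\in B_V$ is a linear combination of elements of $D$, supported in the support of $x$, whose coefficients have total modulus at most $2$.
\item If $n\leq m\leq p$, then the dimension $d$ of the space of functions on $D_p^n$ satisfies $5^{2d}\leq g(p)$.
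\end{enumerate}
\end{lemma}
\begin{proof} For $(i)$, round the real and imaginary parts of each $x_j$ towards zero to obtain $x'\in D$. Then $\|x-x'\|_1\leq\sqrt2\sum_{j\geq m}2^{-j}\leq1$, and we expand $x-x'$ in the basis. For $(ii)$, the number of elements of $D_p$ is at most $\prod_{j\leq p}4^{j+2}=2^{p^2+5p}\leq2^{2p^2}$. So $d\leq2^{2p^3}$ and $5^{2d}\leq2^{2^{2p^3+3}}$, while $2p^3+3\leq2^p$ for $p\geq12$.
\end{proof}

\begin{definition} A tuple $(x^1,\ldots,x^n)$ is \textbf{ordered} if $j\leq j'$ whenever $x^l_j\neq0$, $x^{l'}_{j'}\neq0$, and $l<l'$. For a function $F$ defined on $D_p^n$, we write $[F]_p$ for the maximum of $|F|$ over the ordered tuples in $D_p^n$.
\end{definition}

Consecutive vectors of an ordered tuple may share an index. Applying one coordinate projection to all entries of an ordered tuple gives an ordered tuple. This lets us merge approximations on the different $V_p$ into a single one.

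\begin{lemma}\label{gluelem} Let $F:D^n\to\C$, and let $\beta(m)\leq\cdots\leq\beta(N)$ be non-negative numbers. Suppose that for each $p$ there is an $n$-linear form $A_p$ on $V_p$ with $[F-A_p]_p\leq\beta(p)$. Then there is an $n$-linear form $A$ on $V$ with $[F-A]_p\leq8\beta(p)$ for all $p$.
\end{lemma}
\begin{proof} Let $p_0=N$. As long as it exists, let $p_{t+1}$ be the largest $p\in[m,p_t)$ with $\beta(p)\leq\beta(p_t)/2$. Let $\pi_t$ be the projection onto $V_{p_t}$, applied to every entry of a tuple, and define:
\[ A=A_{p_0}+\sum_{t\geq1}(A_{p_t}-A_{p_{t-1}})\circ\pi_t \]
Let $x$ be an ordered tuple in $D_{p_s}^n$. Then $\pi_tx=x$ for $t\leq s$, so the first part of the sum telescopes:
\[ A(x)=A_{p_s}(x)+\sum_{t>s}(A_{p_t}-A_{p_{t-1}})(\pi_tx) \]
Each $\pi_tx$ is an ordered tuple in $D_{p_t}^n$, on which both $A_{p_t}$ and $A_{p_{t-1}}$ approximate $F$. Therefore:
\[ |F(x)-A(x)|\leq\beta(p_s)+\sum_{t>s}\big(\beta(p_t)+\beta(p_{t-1})\big)\leq4\beta(p_s) \]
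Given $p$, take the largest $s$ with $p_s\geq p$. Then $\beta(p_s)\leq2\beta(p)$, which gives the result.
\end{proof}

\begin{proposition}\label{ordprop} Let $1\leq n\leq m$, and let $U:D^n\to\C$ have defect at most $\varepsilon$. Then there is an $n$-linear form $A$ on $V$ with $[U-A]_N\leq(65\Lambda)^n\varepsilon$.
\end{proposition}
\begin{proof} We use induction on $n$, for all $N$ at once. The case $n=1$ is the definition of the defect. Let $n\geq2$ and $c=(65\Lambda)^{n-1}$. For each $x\in D^{n-1}$, choose numbers $b_m(x),\ldots,b_N(x)$ such that:
\begin{equation}\label{bdef} \Big|U(x,y)-\sum_jy_jb_j(x)\Big|\leq\varepsilon\qquad\text{for all }y\in D \end{equation}
For $y\in D$, the function $\sum_jy_jb_j$ on $D^{n-1}$ is within $\varepsilon$ of $U(-,y)$, so its defect is at most $2\varepsilon$. By Lemma \ref{gridlem}.(i), it follows that:
\[ \dft\Big(\sum_jy_jb_j\Big)\leq4\varepsilon\|y\|\qquad\text{for all }y\in V \]
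Let $\beta_j(p)$ be the defect of the restriction of $b_j$ to $D_p^{n-1}$, which is non-decreasing in $p$. By Lemma \ref{gridlem}.(ii), we may apply Lemma \ref{suplem} to the space of functions on $D_p^{n-1}$, with the defect as its seminorm. This gives:
\begin{equation}\label{betasum} \sum_j|y_j|\,\beta_j(p)\leq8\Lambda\varepsilon\|y\|\qquad\text{for all $y$ supported in }[p,N] \end{equation}
Now fix $j$. By the induction hypothesis on each $V_p$, followed by Lemma \ref{gluelem}, there is an $(n-1)$-linear form $A_j$ on $V$ such that:
\begin{equation}\label{Ajdef} [b_j-A_j]_p\leq8c\,\beta_j(p)\qquad\text{for all }p \end{equation}
Define $A(x,y)=\sum_jy_jA_j(x)$. Let $(x,y)$ be an ordered tuple in $D^n$, and let $p$ be the first index in the support of $y$, or $p=N$ if $y=0$. Then $x$ is an ordered tuple in $D_p^{n-1}$ and $y$ is supported in $[p,N]$. So we have:
\begin{align*}
|U(x,y)-A(x,y)|&\leq~\varepsilon+\sum_j|y_j|\,|b_j(x)-A_j(x)| \tag{by \ref{bdef}}\\
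&\leq~\varepsilon+8c\sum_j|y_j|\,\beta_j(p) \tag{by \ref{Ajdef}}\\
&\leq~\varepsilon+64\Lambda c\,\varepsilon \tag{by \ref{betasum}}
\end{align*}
This is at most $(65\Lambda)^n\varepsilon$, as required.
\end{proof}

It remains to remove both the grid and the ordering. We set $C_1=520\Lambda^2$.

\begin{theorem}\label{stabthm} Let $m\geq m_0$ and $1\leq n\leq m\leq N$. If $U:B_V^n\to\C$ is bounded and symmetric, and has defect at most $\varepsilon$, then there is a symmetric $n$-linear form $A$ on $V$ with $|U-A|\leq C_1^n\varepsilon$ on $B_V^n$.
\end{theorem}
\begin{proof} Apply Proposition \ref{ordprop} to the restriction of $U$ to $D^n$. The values of the resulting form $A$ on ordered tuples depend only on the numbers $A(e_{j_1},\ldots,e_{j_n})$ with $j_1\leq\cdots\leq j_n$. So we may replace $A$ by the symmetric form for which these numbers are the same. Then $E=U-A$ is symmetric, has defect at most $\varepsilon$, and $M=\sup_{B_V^n}|E|$ is finite.

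First consider an ordered tuple in $B_V^n$. Lemma \ref{gridlem}.(i) expands it into ordered tuples in $D^n$. By Lemma \ref{explem} with $L=2$, the value of $|E|$ on it is at most:
\[ M_0=(130\Lambda)^n\varepsilon+2n2^n\varepsilon \]
By symmetry, this bound also holds on every permutation of an ordered tuple.

Now let $(x^1,\ldots,x^n)\in B_V^n$ be arbitrary, and let $\eta=(n^2\Lambda^n)^{-1}$. Call a set of indices $I$ \emph{small} if $\|P_Ix^l\|\leq\eta$ for all $l$. We claim that $[m,N]$ can be partitioned into at most $g(m)$ intervals, each of which is small or a singleton. Starting from the left, take the longest small interval, which may be empty, then the next index as a singleton, and repeat. In each completed round, the union of the two pieces is not small. Let $k=\lceil\Lambda/\eta\rceil$, so that $2nk+1\leq g(m)$ by (\ref{m0}). By Lemma \ref{manylem}, for a fixed $l$ there are fewer than $k$ disjoint sets $I$ with $\|P_Ix^l\|>\eta$. So at most $nk$ rounds are completed, and there are at most $2nk+1$ intervals. This proves the claim.

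For each interval $I$ of the partition, let $c^l_I=\|P_Ix^l\|$. Omitting zero terms, write $x^l=\sum_Ic^l_Ix^{l,I}$, where $x^{l,I}$ is a unit vector supported in $I$. Lemma \ref{manylem} gives $\sum_Ic^l_I\leq\Lambda$. We expand $E(x^1,\ldots,x^n)$ by Lemma \ref{explem} and separate the choices $(I_1,\ldots,I_n)$ into two kinds. If only singletons are repeated, then $(x^{1,I_1},\ldots,x^{n,I_n})$ is a permutation of an ordered tuple. Otherwise some small interval is repeated, and the coefficients of all such choices add up to at most:
\[ \sum_{l<l'}\Lambda^{n-2}\sum_{I\text{ small}}c^l_Ic^{l'}_I\leq\binom n2\eta\Lambda^{n-1}\leq\frac12 \]
Therefore $|E(x^1,\ldots,x^n)|\leq2n\Lambda^n\varepsilon+\Lambda^nM_0+M/2$. Taking the supremum, and using that $M$ is finite, we obtain:
\[ M\leq2\Lambda^n(M_0+2n\varepsilon)\leq4(130\Lambda^2)^n\varepsilon\leq C_1^n\varepsilon \qedhere \]
\end{proof}

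\section{Antiderivatives on Tsirelson's Space}\label{mainsec}

We can now carry out our main objective. On each $X_N$ we start from an arbitrary antiderivative, and subtract a holomorphic function so that the result is bounded independently of $N$. We build this function one degree at a time (Lemma \ref{deglem}), sum over the degrees (Proposition \ref{sumprop}), and then let $N$ tend to infinity. All constants in this section depend only on $\kappa$.

In degree $n$ we can afford an error which is exponential in $n$. So Proposition \ref{finprop} is good enough for roughly the first $n$ coordinates, and Theorem \ref{stabthm} handles all the others. The use of torus averages, and of points at which a monomial is largest, is taken from \cite[Section 5]{lempert2}.

\begin{lemma}\label{deglem} There is a constant $C_2\geq1$ with the following property. Let $u\in C^1(B_N(1))$ satisfy $|\dbar u|_0\leq1$ and $|\dbar u|_1\leq1$. For $n\in\N$, let:
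\[ u_n(z)=\int_\T u(\theta z)\theta^{-n}\dd\theta \]
Then there is an $n$-homogeneous holomorphic polynomial $Q_n$ on $X_N$ such that $|u_n(z)-Q_n(z)|\leq C_2^{n+1}$ whenever $\|z\|\leq1/4$.
\end{lemma}
\begin{proof} Let $m=n+m_0$. If $N<m$, Proposition \ref{finprop} gives a holomorphic function within $12^m$ of $u$ on the ball of radius $1/2$, and we take $Q_n$ to be its homogeneous part of degree $n$. So assume that $N\geq m$, and write $X_N=H\oplus V$, where $H=X_{m-1}$ and $V$ is as in Section \ref{stabsec}.

Let $\alpha\in\N^{m-1}$ with $|\alpha|\leq n$, and let $b=n-|\alpha|$. Choose a point $a_\alpha$ at which the monomial $a\mapsto a^\alpha$ has the largest modulus on $\{a\in H:\|a\|\leq1/4\}$. Using one copy of the scalar action for each variable, define $U_\alpha:B_V^b\to\C$ by:
\[ U_\alpha(y^1,\ldots,y^b)=\int_{\T^{m-1}}\int_{\T^b}u\Big(t\cdot a_\alpha+\frac1{4b}\sum_{l=1}^b\theta_ly^l\Big)\,t^{-\alpha}\,\theta_1^{-1}\cdots\theta_b^{-1}\dd\theta\dd t \]
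When $b=0$, the inner sum and integral are absent and $U_\alpha$ is a constant. The argument of $u$ has norm at most $1/2$, so $U_\alpha$ is bounded, and it is clearly symmetric. By Corollary \ref{unitcor}, the integral over $\theta_l$ is within $1/8$ of a linear functional of $y^l$. This remains true after integrating over the other variables, so $\dft(U_\alpha)\leq1$. By Theorem \ref{stabthm}, there is a $b$-linear form $A_\alpha$ on $V$ with:
\begin{equation}\label{UA} |U_\alpha-A_\alpha|\leq C_1^n\qquad\text{on }B_V^b \end{equation}
When $b=0$ we take $A_\alpha=U_\alpha$. For $a\in H$ and $y\in V$, and with $0^0=1$, define:
\[ Q_n(a+y)=\sum_{|\alpha|\leq n}\frac{a^\alpha}{a_\alpha^\alpha}\,\frac{b^b}{b!}\,A_\alpha(4y,\ldots,4y) \]
This is an $n$-homogeneous polynomial.

To estimate it, fix $z=a+y$ with $\|z\|\leq1/4$, so that $\|a\|\leq1/4$ and $\|y\|\leq1/4$. The subspace $W=H+\C y$ is spanned by at most $m$ disjointly supported vectors. By Proposition \ref{finprop}, on the unit ball of $W$ we have $u=h+v$, where $h$ is holomorphic and $|v|\leq12^m$ on the closed ball of radius $1/2$. Expand $h$ in a power series:
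\[ h(a'+\zeta y)=\sum_{\alpha,k}c_{\alpha,k}\,(a')^\alpha\zeta^k\qquad(a'\in H) \]
The integrals defining $u_n(z)$ and $U_\alpha(4y,\ldots,4y)$ only involve points of $W$ of norm at most $1/2$, so we may evaluate them using $h$, up to an error of $12^m$. The coefficient of $\theta_1\cdots\theta_b$ in $(\theta_1+\cdots+\theta_b)^k$ is $b!$ if $k=b$, and is zero otherwise. Hence:
\begin{equation}\label{twoest} \Big|u_n(z)-\sum_{|\alpha|\leq n}c_{\alpha,b}\,a^\alpha\Big|\leq12^m \qquad\qquad \Big|U_\alpha(4y,\ldots,4y)-\frac{b!}{b^b}\,c_{\alpha,b}\,a_\alpha^\alpha\Big|\leq12^m \end{equation}
We have $|a^\alpha|\leq|a_\alpha^\alpha|$ and $b^b/b!\leq e^n$, and there are at most $2^{n+m}$ multi-indices $\alpha$. So (\ref{UA}) and (\ref{twoest}) give:
\[ |u_n(z)-Q_n(z)|\leq12^m+2^{n+m}e^n\,(12^m+C_1^n) \]
Since $m=n+m_0$, this is at most $C_2^{n+1}$ for a suitable $C_2$.
\end{proof}

From now on, let $r=1/(8C_2)$ and $C_3=36+2C_2$.

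\begin{proposition}\label{sumprop} Let $f$ be a closed $(0,1)$-form on $B_N(1)$ with $|f|_0\leq1$ and $|f|_1\leq1$. Then $f$ has an antiderivative $v\in C^1(B_N(r))$ with $|v|\leq C_3$.
\end{proposition}
\begin{proof} By Propositions \ref{finprop} and \ref{regprop}.(ii), $f$ has an antiderivative $u\in C^1(B_N(1))$. Let $Q_n$ be as in Lemma \ref{deglem}. Every point of $B_N(r)$ has the form $\zeta w$ with $\|w\|=1/4$ and $|\zeta|<1/(2C_2)$. Since $|Q_n(w)|\leq C_2^{n+1}+\sup_{\|z\|\leq1/4}|u(z)|$, the series $Q=\sum_nQ_n$ converges uniformly on $B_N(r)$. So $Q$ is holomorphic there, and $v=u-Q$ is an antiderivative of $f$.

To bound $v$, apply Proposition \ref{finprop} to the line $\C w$. It gives a power series $\sum_nc_n\zeta^n$ which is within $12$ of $u(\zeta w)$ for $|\zeta|\leq2$. Taking Fourier coefficients on $|\zeta|=1$ shows that $|c_n-u_n(w)|\leq12$. Therefore, for $|\zeta|<1/(2C_2)$:
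\begin{align*}
|v(\zeta w)|&\leq~12+\sum_n|c_n-Q_n(w)|\,|\zeta|^n\\
&\leq~12+\sum_n(12+C_2^{n+1})(2C_2)^{-n} \tag{Lem \ref{deglem}}
\end{align*}
and this is at most $C_3$.
\end{proof}

\begin{proposition}\label{localprop} Let $f$ be a closed $(0,1)$-form on $B(1)\subseteq X$ with $|f|_0\leq1$ and $|f|_1\leq1$. Then $f$ has an antiderivative on $B(r/2)$.
\end{proposition}
\begin{proof} Let $v_N$ be the antiderivative of the restriction of $f$ to $X_N$ given by Proposition \ref{sumprop}. For $c\in B_N(r/2)$ and $\|w\|=r/2$, Corollary \ref{unitcor} gives $|\partial v_N(c;w)|\leq C_3+2$. Since also $|\dbar v_N|_0\leq1$, the $v_N$ have a common Lipschitz constant on the balls $B_N(r/2)$.

Let $\pi_N$ be the projection onto $X_N$. The functions $v_N\circ\pi_N$ on $B(r/2)$ are uniformly bounded and uniformly Lipschitz. As $X$ is separable, a subsequence converges uniformly on compact sets to a function $u$. Now $v_N\circ\pi_N$ is an antiderivative of the form $(z;\xi)\mapsto f(\pi_Nz;\pi_N\xi)$. These forms converge to $f$ uniformly on compact sets, because $f$ is Lipschitz and $\pi_N$ converges to the identity uniformly on compact sets. By Proposition \ref{regprop}.(i), $u$ is an antiderivative of $f$.
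\end{proof}

\begin{theorem}\label{mainthm} Let $X$ be of Tsirelson type, for example Tsirelson's reflexive space, and let $\Omega\subseteq X$ be pseudoconvex and open. For every closed, locally Lipschitz $(0,1)$-form $f$ on $\Omega$ there is a $u\in C^1(\Omega)$ with $\dbar u=f$. If $f$ is of class $C^k$, where $1\leq k\leq\infty$, then so is $u$.
\end{theorem}
\begin{proof} After a translation, a dilation, and multiplication of $f$ by a constant, Proposition \ref{localprop} applies near any point of $\Omega$. So $\Omega$ is covered by open sets $\Omega_i$ on which $f$ has antiderivatives $u_i$. The differences $u_i-u_j$ form a holomorphic cocycle. By Theorem \ref{vanthm}, there are holomorphic functions $h_i$ on $\Omega_i$ with $u_i-u_j=h_i-h_j$ on the overlaps. The functions $u_i-h_i$ then glue to an antiderivative on $\Omega$, whose regularity is given by Proposition \ref{regprop}.(ii).
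\end{proof}

Pseudoconvexity was only used for the gluing. So closed smooth $(0,1)$-forms have local antiderivatives on every complex manifold modelled on a space of Tsirelson type.

\section{Vector-Valued Forms}\label{vecsec}

Forms and antiderivatives with values in a Banach space $Y$ are defined as in Section \ref{formsec}, with the equations tested against continuous linear functionals on $Y$. Our use of Lemma \ref{suplem} relied on the values being scalars, since otherwise the space of functions on the grid need not have small dimension. In this section, we show that this restriction cannot be removed. The counterexample is again assembled from functions on the unit: it is a complex Riesz product, a classical device from the theory of lacunary series.

\begin{theorem}\label{vecthm} Let $X$ be an infinite-dimensional complex Banach space with an unconditional basis, not isomorphic to $\ell^1$. Then there are a Banach space $Y$ and a closed $Y$-valued $(0,1)$-form of class $C^\infty$ on $X$ which has no antiderivative on any neighbourhood of $0$.
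\end{theorem}
\begin{proof} Let $\lambda_N=\sup\{\|z\|_1:z\in B_N(1)\}$. Since $X$ is not isomorphic to $\ell^1$, we have $\lambda_N\to\infty$. Fix $k\geq1$ and let $\eta=1/(16k^3)$. Choose $N=N_k$ so large that $\lambda=\lambda_N$ and $\gamma=\eta\lambda/(8k)$ satisfy:
\begin{equation}\label{gamma} \lambda^{k+1}e^{-\gamma}\leq2^{-k}\qquad\qquad e^{2\gamma}\geq k+1 \end{equation}
Let $Y_k\subseteq C(\T^N)$ be the closed subspace of functions whose Fourier coefficients vanish at every $\alpha\in\N^N$. Define $\Phi,\Psi:X_N\to C(\T^N)$ by:
\[ \Phi(z)(t)=\prod_{j=1}^N\big(1+\eta z_jt_j-\eta\,\overline{z_jt_j}\big)\qquad\qquad\Psi(z)(t)=\prod_{j=1}^N(1+\eta z_jt_j) \]
The map $\Psi$ is holomorphic, and $\Phi-\Psi$ takes values in $Y_k$. So $f_k=e^{-2\gamma}\,\dbar\Phi$ is a closed smooth form with values in $Y_k$.

We first check that $f_k$ is small. The $j$-th factor of $\Phi$ has real part $1$, so its modulus lies between $1$ and $\exp(2\eta^2|z_j|^2)$. On $B_N(k)$ we have $\sum_j|z_j|^2\leq\|z\|_\infty\|z\|_1\leq k^2\lambda$, and hence $\|\Phi(z)\|\leq e^\gamma$. Each factor is real affine in $z_j$, and its derivative in a direction $\xi$ has modulus at most $2\eta|\xi_j|\leq|\xi_j|$. By the Leibniz rule, the $s$-th derivative of $\Phi$ has norm at most $\lambda^se^\gamma$ on $B_N(k)$. So by (\ref{gamma}), $f_k$ and its first $k$ derivatives are bounded by $2^{-k}$ on $B_N(k)$.

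Next we check that its antiderivatives are large. Let $v:B_N(1/k)\to Y_k$ be an antiderivative of $f_k$. Then $h=\Phi-e^{2\gamma}v$ is holomorphic, and $h-\Psi$ takes values in $Y_k$. For a holomorphic map $G(z)=\sum_\alpha z^\alpha G_\alpha$ into $C(\T^N)$, we have:
\[ \int_{\T^N}G(t\cdot z)(\overline t)\dd t=\sum_{\alpha\in\N^N}z^\alpha\,\widehat{G_\alpha}(\alpha) \]
This vanishes when $G$ takes values in $Y_k$, and therefore:
\[ \int_{\T^N}h(t\cdot z)(\overline t)\dd t=\int_{\T^N}\Psi(t\cdot z)(\overline t)\dd t=\prod_{j=1}^N(1+\eta z_j) \]
Take $z\in B_N(1/k)$ with non-negative coordinates and with $\|z\|_1$ approaching $\lambda/k$. Since $1+s\geq e^{s/2}$ on $[0,1]$, we get $\sup\|h\|\geq e^{\eta\lambda/(2k)}=e^{4\gamma}$. So by (\ref{gamma}):
\begin{equation}\label{large} \sup_{B_N(1/k)}\|v\|\geq e^{2\gamma}-e^{-\gamma}\geq k \end{equation}

Finally, let $Y$ be the $\ell^1$-sum of the spaces $Y_k$. Pull each $f_k$ back to $X$ along the projection onto $X_{N_k}$, and let $f=\sum_kf_k$. This series and all of its derivatives converge uniformly on bounded sets, so $f$ is a closed form of class $C^\infty$. Suppose that $f$ had an antiderivative $u$ near $0$. By continuity, $u$ would be bounded on a ball about $0$. For all large $k$, the $k$-th component of $u$ would restrict to an antiderivative of $f_k$ on $B_{N_k}(1/k)$, with a bound independent of $k$. This contradicts (\ref{large}).
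\end{proof}

In particular, Theorems \ref{mainthm} and \ref{vecthm} both apply to Tsirelson's space. So no argument which works equally well for every coefficient space can prove Theorem \ref{mainthm}, and among spaces with an unconditional basis, the vector-valued version of Lempert's theorem belongs to $\ell^1$ alone.

\begin{thebibliography}{99}

\bibitem{bet}
Blute, R., Ehrhard, T., Tasson, C.: A convenient differential category.
\newblock Cahiers de Topologie et G\'eom\'etrie Diff\'erentielle Cat\'egoriques \textbf{53}, 211--232 (2012)

\bibitem{co}
Casazza, P.G., Odell, E.: Tsirelson's space and minimal subspaces.
\newblock In: Texas Functional Analysis Seminar 1982--1983, Longhorn Notes, pp. 61--72. University of Texas (1983)

\bibitem{cs}
Casazza, P.G., Shura, T.J.: Tsirelson's Space.
\newblock Lecture Notes in Mathematics, vol. 1363. Springer (1989)

\bibitem{ck}
Christ, M., Kiselev, A.: Maximal functions associated to filtrations.
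\newblock Journal of Functional Analysis \textbf{179}, 409--425 (2001)

\bibitem{dz}
Defant, A., Zerhusen, A.B.: Local solvability of the $\dbar$-equation on $\mathcal{L}_1$-spaces.
\newblock Archiv der Mathematik \textbf{90}, 545--553 (2008)

\bibitem{dfko}
Dilworth, S.J., Ferenczi, V., Kutzarova, D., Odell, E.: On strongly asymptotic $\ell_p$ spaces and minimality.
\newblock Journal of the London Mathematical Society \textbf{75}, 409--419 (2007)

\bibitem{fj}
Figiel, T., Johnson, W.B.: A uniformly convex Banach space which contains no $\ell_p$.
\newblock Compositio Mathematica \textbf{29}, 179--190 (1974)

\bibitem{johnson}
Johnson, W.B.: A reflexive Banach space which is not sufficiently Euclidean.
\newblock Studia Mathematica \textbf{55}, 201--205 (1976)

\bibitem{kalton}
Kalton, N.J.: The three space problem for locally bounded $F$-spaces.
\newblock Compositio Mathematica \textbf{37}, 243--276 (1978)

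\bibitem{lemay}
Lemay, J.S.P.: Convenient antiderivatives for differential linear categories.
\newblock Mathematical Structures in Computer Science \textbf{30} (2020)

\bibitem{lempert1}
Lempert, L.: The Dolbeault complex in infinite dimensions I.
\newblock Journal of the American Mathematical Society \textbf{11}, 485--520 (1998)

\bibitem{lempert2}
Lempert, L.: The Dolbeault complex in infinite dimensions II.
\newblock Journal of the American Mathematical Society \textbf{12}, 775--793 (1999). arXiv:math/9803117

\bibitem{lempert3}
Lempert, L.: The Dolbeault complex in infinite dimensions III. Sheaf cohomology in Banach spaces.
\newblock Inventiones Mathematicae \textbf{142}, 579--603 (2000)

\bibitem{mazet}
Mazet, P.: Analytic Sets in Locally Convex Spaces.
\newblock North-Holland (1984)

\bibitem{patyi}
Patyi, I.: On the $\dbar$-equation in a Banach space.
\newblock Bulletin de la Soci\'et\'e Math\'ematique de France \textbf{128}, 391--406 (2000)

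\bibitem{raboin}
Raboin, P.: Le probl\`eme du $\dbar$ sur un espace de Hilbert.
\newblock Bulletin de la Soci\'et\'e Math\'ematique de France \textbf{107}, 225--240 (1979)

\bibitem{tsirelson}
Tsirelson, B.S.: Not every Banach space contains an imbedding of $\ell_p$ or $c_0$.
\newblock Functional Analysis and its Applications \textbf{8}, 138--141 (1974)

\bibitem{yuzhang}
Yu, J., Zhang, X.: $L^2$ estimates and existence theorems for the $\dbar$ operators in infinite dimensions, I.
\newblock arXiv:2002.02260 (2020)

\end{thebibliography}

\end{document}
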